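\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}

\begin{document}
\title{Stable Tarski monsters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinite finitely generated simple groups whose first-order theory is stable. Every non cyclic torsion-free hyperbolic group has such a quotient $M$, with all proper subgroups cyclic. Moreover $M$ is an elementary subgroup of $M*\Z$. We deduce that acylindrical hyperbolicity is not preserved by elementary equivalence among finitely generated groups. We also obtain continuum many stable theories with a simple homogeneous model having property (T).
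\end{abstract}

\section{Introduction}

The solution of Tarski's problem by Sela \cite{Sel6} and Kharlampovich--Myasnikov \cite{KM} opened free and hyperbolic groups to model theory. It led Perin and Sklinos \cite{PS}, and independently Ould Houcine \cite{OH}, to the homogeneity of free groups. It also led to Sela's theorem that torsion-free hyperbolic groups are stable \cite{Sel8}, which brought a new kind of example to a subject built around abelian and algebraic groups. These examples are very far from simple. It is natural to ask whether the same geometry can produce simple stable groups which are not algebraic. To our knowledge, no infinite finitely generated simple group was known to be stable.

A group is \emph{stable} if for every formula $\delta(\bar x,\bar y)$ there is a bound on the length of sequences $(\bar a_i),(\bar b_j)$ such that $\delta(\bar a_i,\bar b_j)$ holds exactly when $i<j$. By a \emph{Tarski monster} we mean a non abelian group whose proper non trivial subgroups are all infinite cyclic. Our main result is

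\begin{thm}\label{Main}
Let $G$ be a non cyclic torsion-free hyperbolic group, and let $\Phi$ be a finite set of formulas with parameters which hold in $G$. Then $G$ has a quotient $M$, in which $\Phi$ holds, such that
\begin{enumerate}
\item $M$ is a torsion-free simple Tarski monster;
\item $M$ is stable;
\item $M$ is an elementary subgroup of $M*\Z$.
\end{enumerate}
\end{thm}

In particular, some ultraproduct of two-generated simple stable groups is elementarily equivalent to the free group. The groups $M$ are not superstable, since $M*\Z$ is not \cite{Poi}, so there is no conflict with the Cherlin--Zilber conjecture.

Osin asked whether acylindrical hyperbolicity is an elementary invariant of finitely generated groups. See \cite{And}, where Andr\'e obtains positive results under a finite presentability assumption, and \cite{AF}. The group $M*\Z$ is acylindrically hyperbolic, while $M$ has no non abelian free subgroup. Hence:

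\begin{cor}
Acylindrical hyperbolicity is not preserved by elementary equivalence among finitely generated groups, even among stable ones.
\end{cor}

Recall that a countable group is \emph{homogeneous} if finite tuples with the same type lie in the same automorphism orbit. We also get:

\begin{prop}\label{Many}
There are $2^{\aleph_0}$ pairwise elementarily inequivalent stable simple Tarski monsters which are homogeneous and have property (T).
\end{prop}

Tarski monsters are due to Olshanskii, who showed that they arise as direct limits of quotients of any non cyclic torsion-free hyperbolic group \cite{Ols}. We follow this scheme. The difficulty is that first-order properties do not pass to such limits. Indeed, Jaligot, Muranov and Neman \cite{JMN} showed that the bounds in Sela's theorem are not uniform over hyperbolic groups, even for equations. We therefore need quotients which preserve any prescribed finite set of formulas.

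Say that a sequence of morphisms $f_n:A\to A_n$ is \emph{asymptotically elementary} if every formula true of a tuple $\bar a$ in $A$ is true of $f_n(\bar a)$ in $A_n$ for all large $n$.

\begin{thm}\label{Filling}
Let $P$ be a proper non cyclic malnormal quasiconvex subgroup of a torsion-free hyperbolic group $G$. Let $f_n:P\to P_n$ be an asymptotically elementary sequence of epimorphisms onto torsion-free hyperbolic groups. Then the sequence $G\to G/\langle\!\langle\ker f_n\rangle\!\rangle$ is asymptotically elementary.
\end{thm}

The closest earlier results we know of concern sentences in random quotients of free groups \cite{KMS,Mas}, and Sela's theorem that the theory of a free product is determined by the theories of its factors \cite{Sel10}. Our proof is combinatorial and uses neither. It rests on the standard paths of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}, and on systems of bands in the tradition of Makanin \cite{Mak} and Rips (see \cite{BF}). Replacing subwords by free generators goes back to Merzlyakov \cite{Mer}. What we add is an induction which carries this replacement through any number of quantifiers.

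Section \ref{ModelSec} contains the model theory we need. In Section \ref{NormalSec} we construct normal forms for hyperbolic groups and their Dehn fillings. Section \ref{PatternSec} studies finite systems of repetitions in long words, which we call patterns. The key result, that the truth of a formula is decided by a pattern, is stated and illustrated in Section \ref{SpecialSec} and proved in Section \ref{DecideSec}. We deduce Theorem \ref{Filling} in Section \ref{LetterSec}, and build the monsters in Section \ref{MonsterSec}.

\section{Some model theory}\label{ModelSec}

\subsection{Limits of groups}

We take $x=y$ and $xy=z$ as atomic formulas, and build all formulas with $\neg$, $\wedge$ and $\exists$. We write $\F_n$ and $\F_\omega$ for the free groups of rank $n$ and of countable rank.

\begin{fact}\label{Sela}
The free factor $\F_2$ is an elementary subgroup of $\F_3$ \cite{Sel6,KM}. Non cyclic torsion-free hyperbolic groups are stable \cite{Sel8}.
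\end{fact}

\begin{lemma}\label{Retractions}
There is an asymptotically elementary sequence of retractions $\F_2*\langle x\rangle\to\F_2$.
\end{lemma}
\begin{proof}
Enumerate the type of $x$ over $\F_2$. By Fact \ref{Sela}, some $w_n\in\F_2$ satisfies its first $n$ formulas in $\F_2$. Send $x$ to $w_n$.
\end{proof}

\begin{lemma}\label{Limit}
Let $G_0\to G_1\to\cdots$ be epimorphisms with direct limit $M$. Suppose that for every formula $\psi$ and tuple $\bar g$ in $G_0$, the truth value of $\psi(\bar g)$ in $G_n$ is eventually constant. Suppose also that whenever $\exists x\,\psi(\bar g,x)$ is eventually true, so is $\psi(\bar g,h)$ for some $h\in G_0$. Then $M\models\psi(\bar g)$ if and only if $G_n\models\psi(\bar g)$ for all large $n$.
\end{lemma}
\begin{proof}
For atomic formulas this is the definition of the direct limit. The first assumption handles negation, and the second handles $\exists$.
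\end{proof}

\subsection{Nonstandard conventions}

We work in a $(2^{\aleph_0})^+$-saturated nonstandard universe. The word \emph{finite} always means standard finite. Internal words may have infinite (hyperfinite) length, and products and inductions along them are internal. We write $a\ll b$ or $a=o(b)$ if $a/b$ is infinitesimal, and $a\lesssim b$ if $a/b$ is bounded by a standard number.

A sequence $f_n:A\to A_n$ is asymptotically elementary exactly when $f_\nu$ restricts to an elementary embedding $A\to A_\nu$ for every infinite $\nu$. Internal groups are saturated over countable sets of parameters.

\section{Dehn fillings and normal forms}\label{NormalSec}

\subsection{Dehn fillings}

A finite collection of subgroups $P_i\leq G$ is \emph{malnormal} if $P_i\cap gP_jg^{-1}\neq1$ only when $i=j$ and $g\in P_i$. The \emph{Dehn filling} along normal subgroups $N_i\lhd P_i$ is the quotient of $G$ by the normal closure of their union.

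\begin{thm}\label{Dehn}
Let $\{P_i\}$ be a malnormal collection of quasiconvex subgroups of a torsion-free hyperbolic group $G$. There is a finite subset of $G\setminus\{1\}$ with the following property. If the $N_i$ avoid it and the groups $P_i/N_i$ are torsion-free hyperbolic, then the Dehn filling is torsion-free hyperbolic, and the $P_i/N_i$ embed in it as a malnormal collection of quasiconvex subgroups.
\end{thm}

This is the Dehn filling theorem of Osin \cite{Osi} and Groves--Manning \cite{GM}, which applies by \cite[Theorem 7.11]{Bow}. For the absence of torsion see \cite{DG}.

\subsection{Normal forms}

\begin{defi}
A \emph{normal form} on a group $G$ consists of a symmetric generating set $\A$ containing no element equal to its inverse, an integer $\kappa$, and a set of \emph{normal} words over $\A$, such that:
\begin{itemize}
\item[(N1)] each element is represented by a unique normal word; letters, and inverses of normal words, are normal;
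\item[(N2)] a word is normal if and only if its subwords of length at most $3$ are;
\item[(N3)] for normal $u,v$ we can write $u=pu'q$ and $v=q^{-1}v'r$ so that the normal form of $uv$ is $pw'r$, where $u',v',w'$ have length at most $\kappa$.
\end{itemize}
\end{defi}

We call $u',v',w'$ the \emph{center} of the product. Normal words are freely reduced. Every torsion-free group has the trivial normal form, with $\A=G\setminus\{1\}$ and normal words of length at most one.

A normal form on $G$ induces one on $G*F(\X)$: a word is normal if its maximal subwords over $\A$ are normal and it contains no $xx^{-1}$ with $x\in\X^{\pm1}$. Centers then contain no letter of $\X^{\pm1}$.

Now let $P$ be a proper non trivial malnormal quasiconvex subgroup of a torsion-free hyperbolic group $G$. Fix a word length $|\cdot|$ on $P$.

\begin{prop}\label{NF}
There are a symmetric set $S\subset G\setminus P$, a constant $K$, and sets $\Omega(s,s')\subset\{p\in P:|p|\leq K\}$ for $s,s'\in S$, such that the words
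\[
p_0s_1p_1\cdots s_np_n,\qquad p_i\in P,\quad s_i\in S,\quad p_i\notin\Omega(s_i,s_{i+1})\ \text{ for }0<i<n,
\]
with trivial letters omitted, give a normal form on $G$.

For such a word $g$ and a coset $Y\in G/P$, put $|g|_Y=|p_i|$ if $Y=p_0s_1\cdots s_iP$, and $|g|_Y=0$ if $Y$ is none of these cosets. Then
\begin{equation}\label{Sub}
|gg'|_Y\leq|g|_Y+|g'|_{g^{-1}Y}+3K.
\end{equation}
\end{prop}

\begin{proof}
Give each coset of $P$ the word metric of $P$. Nearest point projections between cosets satisfy the projection axioms (see \cite{DGO} and \cite[Section 5]{BBFS}). By \cite[Theorem 4.1]{BBFS} they can be replaced by equivariant non empty sets $\pi_Y(X)\subset Y$ such that $d_Y(X,X')=\operatorname{diam}(\pi_Y(X)\cup\pi_Y(X'))$ satisfies the strong axioms, with a constant $\vartheta>0$. Put $K=3\vartheta$.

The cosets $Y\neq X,X'$ with $d_Y(X,X')>K$ are naturally ordered. Together with $X$ and $X'$ they form the \emph{standard path} from $X$ to $X'$. Call two distinct cosets adjacent if their standard path has no interior vertex. We use the following facts from \cite[2.2--2.5 and 3.6]{BBFS}.
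\begin{itemize}
\item A sequence $Y_0,\dots,Y_n$ is a standard path if and only if consecutive terms are adjacent and $d_{Y_i}(Y_{i-1},Y_{i+1})>K$ for $0<i<n$. In that case $d_{Y_i}(Y_0,Y_{i-1})\leq\vartheta$.
\item In a triangle of standard paths, each side consists of a subpath shared with one neighbouring side, at most three further edges, and a subpath shared with the other.
\end{itemize}

Choose representatives $s$ of the double cosets $PsP$ with $sP$ adjacent to $P$, such that $1\in\pi_P(sP)$ and $s\in\pi_{sP}(P)$. No element swaps $P$ and $sP$, since its square would lie in $P\cap sPs^{-1}=1$. So the set $S$ of representatives can be chosen symmetric. Let
\[
\Omega(s,s')=\{p: d_P(s^{-1}P,ps'P)\leq K\}.
\]

By malnormality, an oriented edge $(aP,asP)$ with $s\in S$ determines $a$ and $s$. Hence the standard path from $P$ to $gP$ gives a unique word as in the statement, which proves (N1) and (N2). Shared subpaths give identical subwords. No edge is shared by all three sides of a triangle, as its three orientations would be incompatible. This proves (N3) with $\kappa=7$.

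Finally, put $\pi_Y(g)=\{g\}$ if $g\in Y$, and $\pi_Y(g)=\pi_Y(gP)$ otherwise. By the first fact, $|g|_Y$ differs from $\operatorname{diam}(\pi_Y(1)\cup\pi_Y(g))$ by at most $K$. The triangle inequality gives (\ref{Sub}).
\end{proof}

Let $f:P\to\bar P$ be an epimorphism, and let $\bar G$ be the filling along its kernel. Call a word $\bar p_0s_1\cdots s_n\bar p_n$, with $\bar p_i\in\bar P$, \emph{normal} if $\bar p_i\notin f(\Omega(s_i,s_{i+1}))$ for $0<i<n$.

\begin{prop}\label{NFbar}
Let $L=7K$. If $f$ is injective on the ball of radius $12L$, then each element of $\bar G$ is represented by a unique normal word.
\end{prop}

\begin{proof}
We use van der Waerden's method of acting on normal words. Give $\bar P$ the quotient word length. Put $m(g)=\max_Y|g|_Y$, and call $g\in G$ \emph{small} if $m(g)\leq L$. A \emph{tail} is a normal word of $G$ which is empty or starts with a letter of $S$.

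A \emph{cut} of a normal word $\bar w$ is an expression $\bar w=\bar a\,\bar b\,f(\gamma)$ such that $\gamma$ is a tail with $m(\gamma)\leq10L$, $\bar b\in\bar P$, and either $\bar a$ is empty or $|\bar b|>3L$. For small $g$, write the normal form of $\gamma g$ as $qr$, with $q\in P$ and $r$ a tail. By (\ref{Sub}), $|q|\leq2L$ and $m(r)\leq12L$. So
\[
\bar w\ast g=\bar a\,(\bar bf(q))\,f(r)
\]
is normal.

This does not depend on the cut. Indeed, a later cut corresponds to $\gamma=\gamma_1b'\gamma'$ with $|b'|>3L$. If $\gamma'g=q'r'$, then $\gamma_1(b'q')r'$ is the normal form of $\gamma g$, and the two results agree.

Cut $\bar w$ at its last letter of length greater than $5L$, or at $\bar p_0$ if there is none. The displayed expression is then itself a cut. It follows that $(\bar w\ast g)\ast g'=\bar w\ast gg'$ whenever $g,g',gg'$ are small.

Let $p\in P$ act by multiplying $\bar p_n$ by $f(p)$, which agrees with $\ast$ for small $p$. Let $s\in S$ act by $\ast$, and let $g\in G$ act through the letters of its normal form. To see that this is an action of $G$, we check that acting by $g$ and then by a letter is the same as acting by their product. This is clear for letters of $P$.

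For $s\in S$, write the normal form of $g$ as $ab\gamma$, where $b$ is its last letter from $P$ of length greater than $4K$. If there is none, $g$ and $gs$ are small and we are done. Otherwise $\gamma s=qr$ is small and $|q|\leq3K$, so the normal form of $gs$ is $a(bq)r$. The words $\gamma s$ and $qr$ have small letters and small prefixes, so they act in the same way.

The kernel of $f$ acts trivially, so $\bar G$ acts. Acting by a letter multiplies the represented element of $\bar G$ by that letter, which gives existence. The letters of a normal word $\bar w$ carry the empty word to $\bar w$, which gives uniqueness.
\end{proof}

\section{Bands and patterns}\label{PatternSec}

In this section and in Section \ref{DecideSec}, $G$ is an internal group with an internal normal form whose constant $\kappa$ is finite. We let $\Gamma$ be the internal free product $G*F(\X)$, with $\X={}^*\mathbb N$.

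\subsection{Patterns}

A \emph{configuration} $c$ is a finite tuple of internal normal words of $\Gamma$. We draw it as a disjoint union of segments with labelled oriented edges, and identify it with the tuple of elements it represents. A \emph{band} is a label preserving isometry between two non degenerate subsegments, its \emph{bases}. It may reverse the direction of reading.

\begin{defi}
A \emph{pattern} $D$ on $c$ is a finite set of bands together with a finite set of points, called \emph{marks}, which contains the endpoints of all words and bases. Two oriented edges are \emph{equivalent} if an internal composition of bands and their inverses takes one to the other. The points which such compositions take to marks are the \emph{vertices}. They divide $c$ into \emph{tiles}. A tile is \emph{long} if its length is infinite.
\end{defi}

We write $D\leq D'$ if $D$-equivalent edges are $D'$-equivalent and $D$-vertices are $D'$-vertices. The pattern $D\vee D'$ is obtained by taking the union of the bands and of the marks.

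Bands take tiles to tiles. No tile is equivalent to its own reverse, since normal words are reduced and no letter is its own inverse. So distinct edges of a tile are inequivalent.

We shall often use the following \emph{transport argument} (compare \cite{PR}). Let $J$ be a segment containing a vertex, and follow a composition of bands taking this vertex to a mark. Either the composition carries all of $J$, or at the first failure the current image of $J$ contains an endpoint of a base. In both cases $J$ is carried to a segment containing a mark. In particular there are finitely many classes of tiles.

\begin{lemma}\label{Restrict}
Let $c'$ be a configuration made of finitely many non overlapping subsegments of $c$ whose endpoints are $D$-vertices. There is a pattern $D|_{c'}$ on $c'$ with the same equivalent edges and the same vertices as $D$.
\end{lemma}

\begin{proof}
This is Makanin's transformation. After cutting words and bands at finitely many vertices, we have to discard some whole words. Add a reversed copy of each word and double the bands, so that all bands preserve orientation.

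Let $e$ be the first tile of a word to be discarded, and throw away identity bands. All bases containing $e$ start at $e$. If there are any, choose a longest one, say the domain of $\beta$. Its image does not contain $e$. Move every other base containing $e$ by $\beta$, and then delete $e$ from the word and from $\beta$. If no base contains $e$, simply delete it.

This step preserves the equivalence on the remaining tiles and does not increase the number of bands. Repeating it hyperfinitely many times removes the unwanted words. Finally, mark the endpoints of one tile in each class.
\end{proof}

If $E$ is a pattern on $c'$, then $(D\vee E)|_{c'}$ and $D|_{c'}\vee E$ have the same equivalent edges and vertices, since a composition can travel outside $c'$ only by bands of $D$.

\subsection{Hulls}

Let $\Gamma_0=G*F(\X_0)$, with $\X_0\subset\X$ hyperfinite, contain all the letters of $c$. Let $T_D$ be the finite set of classes of long tiles, each with a chosen orientation. The \emph{hull} $[c]_D$ is the tuple in $\Gamma_0*F(T_D)$ obtained by replacing each long tile by its class and keeping the labels of the finite tiles. Its words are normal. We define $[J]_D$ in the same way for any segment $J$ between vertices.

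To evaluate a formula on a hull, identify $T_D$ with unused elements of $\X$. Internal isomorphisms $\Gamma_0*F(T)\to\Gamma_0*F(T')$ fixing $\Gamma_0$ extend to automorphisms of $\Gamma$, so they preserve truth. In particular the identification is irrelevant.

Replacing each tile by its label defines the \emph{evaluation} morphism, which takes $[c]_D$ to $c$. If $E\leq D$, subdividing tiles defines a morphism $\Gamma_0*F(T_E)\to\Gamma_0*F(T_D)$ which takes $[c]_E$ to $[c]_D$. Here $D$ may be a pattern on a larger configuration.

\begin{fact}\label{Hopf}
An epimorphism $A*\F_n\to A*\F_m$ which is the identity on $A$, where $m\geq n$, is an isomorphism.
\end{fact}

This follows from the folding proof of Grushko's theorem. Fold the graph of groups which represents the morphism. A fold which is not an isomorphism lowers the rank of the underlying graph, and this is impossible because its fundamental group maps onto $\F_m$.

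Give the letters of $\Gamma_0$ weight $1$, and give a tile the total weight of its letters. Let $\|w\|$ be the total weight of the normal form of $w$. By (N3), $\|uv\|\leq\|u\|+\|v\|+\kappa$. Call a morphism $\phi$ \emph{short} if $\|\phi(w)\|\leq(1+o(1))\|w\|$ for all $w$.

If $\phi$ moves only finitely many free generators, all of infinite weight, it suffices to check this on these generators. Indeed, each of their occurrences in $w$ contributes an error of at most $2\kappa$. This remains true if some of the fixed free generators also have infinite weight.

\begin{defi}
Let $E\leq D$. We say that $D$ is \emph{negligible over} $E$ if each long $E$-tile $t$ contains a $D$-tile $z_t$ of length $(1-o(1))|t|$, and $z_t,z_{t'}$ are $D$-equivalent only when $t,t'$ are $E$-equivalent.
\end{defi}

If $D$ is negligible over $E$, so is every pattern between them.

\begin{lemma}\label{Free}
Suppose that $D$ is negligible over $E$, and let $Z\subset T_D$ be the complement of the classes of the $z_t$. The subdivision morphism, extended by the identity on $Z$, is an isomorphism
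\[
\theta:\Gamma_0*F(T_E\sqcup Z)\to\Gamma_0*F(T_D),
\]
and $\theta^{-1}$ is short.
\end{lemma}
\begin{proof}
We have $\theta(t)=[\alpha_t]_D\,z_t\,[\beta_t]_D$, where the segments $\alpha_t,\beta_t$ have length $o(|t|)$. Solve for the $z_t$ in order of increasing length. Each solution has weight at most $(1+o(1))|z_t|$.
\end{proof}

\subsection{Essential patterns}

An end of a band is a \emph{mismatch} if both bases can be prolonged there by an edge, but the two labels differ. A band is \emph{implied} by a pattern if every edge of its domain is equivalent to its image. The next lemma says that all long repetitions are accounted for by a single pattern.

\begin{lemma}\label{Flat}
Let $D$ be a pattern on $c$ and let $0<\varepsilon\leq1$ be standard. There is a pattern $D^\flat\geq D$ with the following property. Suppose that a band $\beta$ has length at least $\varepsilon|t|$ for every $D$-tile $t$ having an edge in one of its bases. Then $\beta$ is implied by $D^\flat$, and its mismatches are $D^\flat$-vertices.
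\end{lemma}

\begin{proof}
Let $\lambda$ be the greatest length of such a tile. There are finitely many possibilities for $\lambda$, so we may fix it. Covering $\beta$ by smaller bands, we may assume that it has length $\ell=\lceil\varepsilon\lambda\rceil$.

Enlarge each base to a union of tiles, and transport it into the $3\lambda$-neighbourhood $U$ of the marks. A mismatch which is not already a $D$-vertex in either base is transported with the enlarged bases. So we may assume that both bases lie in $U$.

If $\lambda$ is finite, mark all points of $U$ and add all bands between its edges. Suppose now that $\lambda$ is infinite. Then the domain of $\beta$ contains one of finitely many fixed segments $I$ of length $\lfloor\ell/3\rfloor$, and $\beta$ sends the origin of $I$ into one of finitely many fixed segments of length at most $|I|/2$. Fix these two segments and the direction of $\beta$, and consider all maximal bands with these data. If there is at most one, add it.

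Otherwise, let $p$ be the least period of the label of $I$. By the theorem of Fine and Wilf, the images of $I$ differ by multiples of $p$ and lie in one maximal $p$-periodic segment $R'$. Let $R$ be the maximal $p$-periodic segment containing $I$. Add the shifts by $p$ on $R$ and on $R'$, and one of our maximal bands. Add also those, at most two, which align an end of $R$ with the corresponding end of $R'$.

Any remaining maximal band stops, at each of its ends, at an endpoint of $R$ or of $R'$. It is therefore implied by the bands we added, and its ends are vertices.
\end{proof}

Fix $c$. Start with the pattern which has no bands and only the endpoints as marks, and close under three operations:
\begin{itemize}
\item joins;
\item $D\mapsto D^\flat$, for $\varepsilon=1/n$;
\item for a standard real $0<r<1$, marking the point at distance $\lfloor r|t|\rfloor$ from the origin of one tile $t$ in each class.
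\end{itemize}
We get a directed family $\mathcal B$ of at most $2^{\aleph_0}$ patterns. A pattern is \emph{essential} if it is below a member of $\mathcal B$. For essential $E$ we have:
\begin{itemize}
\item[(E1)] Let $\beta$ be a band such that $|t|\lesssim|\beta|$ for every $E$-tile $t$ having an edge in its bases. If each end of $\beta$ is a mismatch, or is an $E$-vertex in one of the bases, then adding $\beta$ keeps $E$ essential.
\item[(E2)] Each point of a long $E$-tile $t$ is within $o(|t|)$ of a point which can be marked while keeping $E$ essential.
\end{itemize}

\begin{prop}\label{Absorb}
For every pattern $D$ on $c$ and every essential pattern $E_0$, there is an essential $E\geq E_0$ such that $D\vee E$ is negligible over $E$.
\end{prop}

\begin{proof}
We enlarge $E$, starting from $E_0$, in rounds. In each round some classes of $E$-tiles are \emph{frozen}, and these are not modified in later rounds. We stop when all unfrozen tiles are finite.

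\emph{One round.} Let $W$ consist of one representative of each unfrozen class. By Lemma \ref{Restrict}, the equivalence induced on $W$ by $D\vee E$ is generated by finitely many bands in $W$.

Suppose that one of these bands $\beta$, not yet used, satisfies $|t|\lesssim|\beta|$ for all current $E$-tiles $t$ in $W$. Extend $\beta$ as far as possible within the words of $W$, and add it to $E$. By (E1), $E$ remains essential. Repeat this as long as possible, which is a finite number of times.

Let $\lambda$ now be the greatest length of an $E$-tile in $W$. If $\lambda$ is finite we stop. Otherwise all unused bands have length $o(\lambda)$, and we freeze the classes in $W$ whose length is comparable to $\lambda$. The equivalence of $D\vee E$ on $W$ is generated by $E$ and the unused bands. So a newly frozen tile $t$ has the following property.
\begin{itemize}
\item[$(*)$] Outside finitely many \emph{bad} segments of length $o(|t|)$, an edge of $t$ is $(D\vee E)$-equivalent to an edge of an $E$-tile of length $\lesssim|t|$ only if the two edges are $E$-equivalent.
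\end{itemize}
Later rounds add bands only in much shorter tiles, so $(*)$ persists.

\emph{The number of rounds is finite.} Let $X$ be the graph obtained from $c$ by identifying $(D\vee E)$-equivalent edges. Initially $\chi(X)$ is finite. Each band we add extends a band which is already implied, so $X$ changes only by folds, and $\chi(X)$ does not decrease.

Since the words are reduced, points of valence less than two in $X$ come from endpoints of words. Hence the number of branch points of $X$ stays bounded. Each new mark is equivalent either to an old vertex or to a mismatch. At a mismatch three edges with distinct labels meet, so its image is, and remains, a branch point.

Thus the number of classes of vertices of $D\vee E$ is bounded. So is the number of classes of tiles, which is the former number minus $\chi(X)$. On the other hand, by $(*)$, edges outside the bad segments of tiles frozen in different rounds lie in different classes of $(D\vee E)$-tiles. This bounds the number of rounds.

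\emph{Adding marks.} Now every long $E$-tile satisfies $(*)$. Go through their classes by decreasing length. In a representative $t$, the $(D\vee E)$-tiles which avoid the bad segments are pairwise inequivalent, hence finite in number. So all bad segments and all vertices in $t$ lie within $o(|t|)$ of a finite set of points.

We may take this set to contain the endpoints of $t$, and its points to be at mutual distances comparable to $|t|$. By (E2), we may move its interior points by $o(|t|)$ and add them to $E$ as marks. By $(*)$, any other new vertices in $t$, or in a tile already treated, lie in bad segments.

At the end, each long $E$-tile has $(D\vee E)$-vertices only at negligible distance from its endpoints. So it contains a tile $z_t$ as required, and the condition on equivalence follows from $(*)$.
\end{proof}

\section{A special case}\label{SpecialSec}

Say that a pattern $D$ on $c$ \emph{decides} a formula $\psi$ if
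\[
\Gamma\models\psi(c)\leftrightarrow\psi([c]_{D'})\qquad\text{for every pattern }D'\geq D.
\]
The key intermediate result is the following.

\begin{thm}\label{Decide}
For every configuration $c$ and every formula $\psi$ without parameters, some pattern on $c$ decides $\psi$.
\end{thm}

Before proving it, let us see what it says about words without repetitions.

\begin{prop}\label{Tarski}
Let $G$ be a standard group with a normal form. Suppose that there are arbitrarily long normal words in which no subword of length two occurs twice, even up to inversion. Then $G$ is an elementary subgroup of $G*\F_\omega$.
\end{prop}

\begin{proof}
We use the Tarski--Vaught test. A witness in $G*\F_\omega$ is a word in elements of $G$ and basis elements $t_1,\dots,t_n$. So suppose that $G*\F_\omega\models\psi(\bar g,t_1,\dots,t_n)$. It is enough to find elements of $G$ which can replace the $t_i$.

Cut an infinite word without repetitions in ${}^*G$ into infinite pieces $\tau_1,\dots,\tau_n$. Let $D$ decide $\psi$ for $c=(\bar g,\tau_1,\dots,\tau_n)$. Every non identity band on $c$ has finite length, so only finitely many edges are equivalent to other edges.

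Hence each $\tau_i$ contains a long tile whose class occurs exactly once in $[c]_D$. An automorphism of $\Gamma$ fixing ${}^*G$ therefore takes $[c]_D$ to $(\bar g,t_1,\dots,t_n)$. Thus $\Gamma\models\psi(c)$, and we conclude by transfer.
\end{proof}

This applies to any non cyclic torsion-free hyperbolic group: take $P$ maximal cyclic in Proposition \ref{NF}, and use words $sp_1sp_2\cdots$ with distinct long $p_i$. It also applies to $A*\langle t\rangle$ for $A$ non trivial and torsion-free, with the words $ta_1ta_2\cdots$. These cases are theorems of Sela \cite{Sel7,Sel10}.

\section{Patterns decide formulas}\label{DecideSec}

We prove Theorem \ref{Decide} by induction on $\psi$, for all configurations at once.

A false atomic formula is false on every hull, because of the evaluation morphism. A true equation $c_1c_2=c_3$ is decided by the three bands given by (N3), with all points of the center marked. A true equality is decided by one band. Boolean combinations are handled by joins.

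Consider $\exists x\,\psi(c,x)$. If it is true, take a witness $x$ and a pattern $D$ on $(c,x)$ which decides $\psi$. For $D'\geq D|_c$, the hull $[x]_{D\vee D'}$ is a witness for $[c]_{D'}$. So $D|_c$ decides the formula.

From now on we assume that $\exists x\,\psi(c,x)$ is false and that no pattern decides it. We shall reach a contradiction by constructing a witness for $c$.

\subsection{A witness for all essential hulls}

For each $B\in\mathcal B$ there is $D'\geq B$ such that $[c]_{D'}$ has a witness. Replace each long $D'$-tile of $c$ by a word of the same length in distinct new generators, using the same word for equivalent tiles. The result is automorphic to $[c]_{D'}$.

By saturation we obtain a single configuration $\tilde c$, with the same lengths as $c$, such that:
\begin{itemize}
\item $\Gamma\models\psi(\tilde c,x)$ for some $x$;
\item edges with equal labels in $\tilde c$ have equal labels in $c$;
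\item for every $B\in\mathcal B$, edges which are $B$-equivalent have equal labels in $\tilde c$, and finite $B$-tiles have the same labels in $\tilde c$ as in $c$.
\end{itemize}
Thus every pattern on $\tilde c$ is a pattern on $c$. Every essential pattern $E$ on $c$ is a pattern on $\tilde c$, and $[\tilde c]_E=[c]_E$. Choose $\Gamma_0$ to contain the letters of $c$, $\tilde c$ and $x$.

By induction, some pattern $D$ on $(\tilde c,x)$ decides $\psi$. Call an essential pattern $E$ \emph{good} if $D\vee E$ is negligible over $E$. Good patterns exist by Proposition \ref{Absorb}, applied to $D|_{\tilde c}$. Choose a good $E$ for which $|T_{D\vee E}|-|T_E|$ is minimal, and replace $D$ by $D\vee E$. Lemma \ref{Free} gives an isomorphism
\[
\theta:Q=\Gamma_0*F(T_E\sqcup Z)\to\Gamma_0*F(T_D).
\]
Put $\xi=\theta^{-1}([x]_D)$. For essential $E'\geq E$, let $\theta_{E'}:Q\to\Gamma_0*F(T_{E'}\sqcup Z)$ be subdivision on $T_E$ and the identity on $Z$.

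\begin{lemma}\label{Witness}
If $E'\geq E$ is good, then $\Gamma\models\psi([c]_{E'},\theta_{E'}(\xi))$.
\end{lemma}

\begin{proof}
Subdivision of the tiles in $T_{E'}$ and in $Z$ defines a morphism
\[
\phi:\Gamma_0*F(T_{E'}\sqcup Z)\to\Gamma_0*F(T_{D\vee E'}).
\]
It takes $([c]_{E'},\theta_{E'}(\xi))$ to $[\tilde c,x]_{D\vee E'}$, which satisfies $\psi$. So it is enough to show that $\phi$ is an isomorphism.

For a vertex $p$ of $D\vee E'$, let $[p]$ be the hull of the prefix ending at $p$. The image of $\phi$ contains $[p]$ for every mark $p$ of $D$ or of $E'$. If a band takes an endpoint $m$ of its domain to $m'$, and takes $p$ to $p'$, then $[p']=[m'][m]^{-1}[p]$. By internal induction the image contains $[p]$ for every vertex $p$, hence every tile.

So $\phi$ is onto. By the choice of $E$ we have $|T_{D\vee E'}|\geq|T_{E'}|+|Z|$, and Fact \ref{Hopf} applies.
\end{proof}

\subsection{Evaluating the witness}

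Regard $Z$ as a set of new letters of $\X$, keeping their infinite weights. Let $g:Q\to\Gamma_0*F(Z)$ fix $\Gamma_0$ and $Z$, and send each element of $T_E$ to its label \emph{in $c$}. Our candidate witness is $g(\xi)$. Evaluation may cause cancellation, and we need to know that a pattern accounts for it.

Let $C\geq E$ be a pattern on a configuration which contains $c$ and consists of words of $\Gamma_0*F(Z)$. We form its hulls over $\Gamma_0*F(Z)$, and write $\theta_C:Q\to\Gamma_0*F(Z)*F(T_C)$ for the subdivision morphism.

\begin{defi}
An element $w\in Q$ is \emph{controlled} if there is such a pattern $C$, on a configuration containing the normal form of $g(w)$, for which $[g(w)]_C=\theta_C(w)$.
\end{defi}

This equality persists when we enlarge the configuration or the pattern. The elements of $T_E\sqcup Z$ are controlled. Controlled elements form a subgroup: for a product, add the bands given by (N3) and mark the center.

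\begin{prop}\label{Control}
The element $\xi$ is controlled.
\end{prop}

Let us first see why this gives the contradiction.

\begin{proof}[End of the proof of Theorem \ref{Decide}]
Let $x'=g(\xi)$. Choose $C$ with $[x']_C=\theta_C(\xi)$. By induction we may assume that its restriction to $(c,x')$ decides $\psi$.

Apply Proposition \ref{Absorb} to $D|_{\tilde c}\vee C|_c$. We get an essential $E'\geq E$ over which both $D\vee E'$ and $C\vee E'$ are negligible. By Lemma \ref{Witness}, the tuple $([c]_{E'},\theta_{E'}(\xi))$ satisfies $\psi$. By Lemma \ref{Free}, an isomorphism takes this tuple to $[c,x']_{C\vee E'}$. Hence $\Gamma\models\psi(c,x')$, contrary to our assumption.
\end{proof}

For a segment $J$ of $(\tilde c,x)$ between $D$-vertices, put $w_J=\theta^{-1}([J]_D)$.

\begin{lemma}\label{Length}
If $w_J$ is controlled, then $\|g(w_J)\|=(1+o(1))|J|$.
\end{lemma}

\begin{proof}
The upper bound holds because $\theta^{-1}$ and $g$ are short.

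For the lower bound, choose $C$ with $[g(w_J)]_C=\theta_C(w_J)$. By Proposition \ref{Absorb}, we may enlarge $C$ so that it is negligible over an essential $E'\geq E$. Taking the hull preserves total weight, so Lemma \ref{Free} gives
\[
\|g(w_J)\|=\|\theta_C(w_J)\|\geq(1-o(1))\,\|\theta_{E'}(w_J)\|.
\]
Now evaluate $T_{E'}\sqcup Z$ using the labels \emph{in $(\tilde c,x)$}. This morphism is short. It takes $\theta_{E'}(w_J)$ to the label of $J$, which is a normal word of length $|J|$. The lower bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Control}]
List $T_D$ by increasing length. We show by induction on $i$ that $w_J$ is controlled whenever all long tiles of $J$ belong to the first $i$ classes.

For $i=0$, the element $w_J=g(w_J)$ is the label of $J$. It is controlled by $E$ together with $D|_J$, whose tiles are all finite.

Let $z$ be the $i$-th class and let $\lambda=|z|$. By the proof of Lemma \ref{Free} and by induction, $\theta^{-1}(z)=atb$, where $t\in T_E\sqcup Z$, the elements $a,b$ are controlled, and
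\[
\|g(t)\|=(1+o(1))\lambda,\qquad\|g(a)\|,\|g(b)\|=o(\lambda).
\]
So $w_J$ is controlled if $J$ contains finitely many occurrences of $z^{\pm1}$. In general, write
\[
J=J_0z^{\epsilon_1}J_1\cdots z^{\epsilon_n}J_n,
\]
where the $J_k$ do not contain $z^{\pm1}$. Write $g(t)=\tau'e\tau''$, where $e$ is a middle letter. If $t\in Z$, then $e=t$ and $\tau',\tau''$ are empty. Substituting, we get
\[
g(w_J)=\nu_0e^{\epsilon_1}\nu_1\cdots e^{\epsilon_n}\nu_n,
\]
where each $\nu_k$ is the normal form of the intervening product. For instance, when $\epsilon_k=\epsilon_{k+1}=1$, it is the normal form of $\tau''g(bw_{J_k}a)\tau'$.

\emph{The displayed word $\nu$ is normal.} Cut $J$ at vertices into chunks of length between $\lambda$ and $3\lambda$. If $I$ is a chunk, or the union of two consecutive chunks, then $w_I$ is controlled. By Lemma \ref{Length}, $\|g(w_I)\|=|I|+o(\lambda)$.

By (N3), when weights are additive in a product up to $o(\lambda)$, only a weight $o(\lambda)$ is removed from each factor. It follows that each occurrence of $g(t)^{\pm1}$ survives in the normal form of its chunk, except for ends of weight $o(\lambda)$. It also follows that multiplying two consecutive chunks changes only ends of weight $o(\lambda)$.

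All these losses are less than $\lambda/100$, so we can make the changes at all junctions simultaneously. The surviving middle of each chunk has at least two letters, or else is a single letter of $Z^{\pm1}$. By (N2) and the definition of normal words in a free product, the resulting word is normal. Every displayed occurrence of $e^{\pm1}$ survives in it. By uniqueness of normal forms, this word is $\nu$.

\emph{A pattern on $\nu$.} Consider the finitely many bands of $D|_J$. Each band whose bases contain $z^{\pm1}$ induces a band on $\nu$, running from the first to the last corresponding occurrence of $e^{\pm1}$. These bands make all the displayed occurrences of $e$ equivalent. We mark their endpoints, which requires finitely many marks.

Follow a composition of bands of $D|_J$ from the $k$-th occurrence of $z^{\pm1}$ to the first. Either it carries all of $z^{\epsilon_k}J_kz^{\epsilon_{k+1}}$, or at some stage the image sticks out of a base. In the second case the image of $J_k$ is adjacent to the first or last occurrence of $z^{\pm1}$ in that base. Hence the induced bands carry each $e^{\epsilon_k}\nu_ke^{\epsilon_{k+1}}$ to one of finitely many such segments, while the original bands carry $J_k$ correspondingly.

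If $t\in T_E$, mark the endpoints of $e$ in a tile of $c$ of class $t$. In all cases we then have $\theta_C(t)=[\tau']_C\,e\,[\tau'']_C$. Consider the finitely many representative indices $k$, together with $k=0$ and $k=n$. The elements $a$, $b$ and $w_{J_k}$ are controlled. So, using (N3), we can enlarge the pattern $C$ until
\[
[\nu_k]_C=[\tau'']_C\;\theta_C(bw_{J_k}a)\;[\tau']_C,
\]
with the evident changes for other signs and for the two end indices. The induced bands propagate these identities to every $k$. Multiplying them gives $[\nu]_C=\theta_C(w_J)$.

Taking $J$ to be the whole word $x$ proves the proposition.
\end{proof}

\section{Changing the letters}\label{LetterSec}

Let $G,G'$ be internal groups with normal forms over $\A,\A'$, and let $\Gamma=G*F(\X)$ and $\Gamma'=G'*F(\X)$. A \emph{matching} is a bijection between finite symmetric subsets of $\A$ and $\A'$ such that a finite word is normal, or represents $1$, if and only if its image does. A family of matchings is \emph{back-and-forth} if each member extends, within the family, to include any given letter of $\A$ or of $\A'$.

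\begin{prop}\label{Transfer}
Let $f$ belong to a back-and-forth family of matchings, and let $c$ be a tuple of finite normal words over its domain. Then $c$ has the same type in $\Gamma$ as $f(c)$ has in $\Gamma'$.
\end{prop}

\begin{proof}
Extend matchings by the identity on $\X$. Call a configuration \emph{tame} if it has a pattern with no long tile. A tame configuration uses finitely many letters. If they are in the domain of $f$, then $f(c)$ is normal by (N2), and is tame for the same pattern. We prove that
\[
\Gamma\models\psi(c)\iff\Gamma'\models\psi(f(c))
\]
for all such $c$ and $f$, by induction on $\psi$.

Equalities are preserved by (N1). By (N3), an equation $c_1c_2=c_3$ amounts to three equalities of subwords and one relation between finite words over $\A$. So it is preserved in both directions.

Suppose that $\Gamma\models\psi(c,x)$. By Theorem \ref{Decide}, some pattern $D$ on $(c,x)$ decides $\psi$. We may enlarge $D$ so that it has no long tile in $c$. Then $[c]_D=c$, and $\psi(c,[x]_D)$ holds. The pattern induced by $D$ shows that $(c,[x]_D)$ is tame. Extend $f$ to its letters and apply the induction hypothesis. The other direction is symmetric.
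\end{proof}

\begin{proof}[Proof of Theorem \ref{Filling}]
Write $G_n=G/\langle\!\langle\ker f_n\rangle\!\rangle$, and fix an infinite $\nu$. Identify $P$ with its image in $P_\nu$. Both ${}^*P$ and $P_\nu$ are saturated elementary extensions of $P$. By Proposition \ref{NFbar}, the normal words over ${}^*S$ and $P_\nu$ satisfy (N1) and (N2) in $G_\nu$.

Consider the bijections between finite symmetric sets of letters which fix the letters of ${}^*S$, and which take letters of ${}^*P$ to letters of $P_\nu$ preserving their joint type over $P$. By saturation they have the back-and-forth property.

We claim that they are matchings. Such a bijection extends to an isomorphism $\phi:A\to A'$ between subgroups of ${}^*P$ and $P_\nu$ which contain $P$, and $\phi$ fixes $P$. It preserves normality, since all the sets $\Omega(s,s')$ lie in $P$.

Let $w$ be a finite word over ${}^*S\sqcup A$. We show by induction on its length that its normal form in ${}^*G$ is a finite word over ${}^*S\sqcup A$, and that $\phi$ takes it to the normal form of $\phi(w)$ in $G_\nu$. Appending a letter of $A$ is immediate.

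Suppose that we append $s\in{}^*S$. Write the current normal form as $ab\gamma$, where $b$ is its last letter in $A\setminus P$. If there is none, omit $a$ and $b$. By (N3) and (\ref{Sub}), the normal form of $\gamma s$ is a finite word over ${}^*S\sqcup P$. Write it as $qr$, with $q\in P$ and $r$ a tail. The relation $\gamma s=qr$ also holds in $G_\nu$. Neither $bq$ nor $\phi(b)q$ lies in $P$, so both $a(bq)r$ and its image under $\phi$ are normal. This proves the claim.

Next we check (N3) for $G_\nu$. Given normal words $u,v$, first remove their longest mutually inverse suffix and prefix. Keep the $\kappa+2$ letters on each side of the junction, or all letters if there are fewer. Transport these words to ${}^*G$ by a matching, and apply (N3) there. Then extend the matching to the center and transport the result back. On each side where we discarded letters, the two outermost letters we kept are unchanged. By (N2) we obtain the normal form of $uv$, in the shape required by (N3).

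Proposition \ref{Transfer} now shows that each tuple of $G$ has the same type in ${}^*G*F(\X)$ as its image has in $G_\nu*F(\X)$. By Theorem \ref{Dehn}, $G_n$ is non cyclic torsion-free hyperbolic for large $n$. So, by Proposition \ref{Tarski}, $G$ and $G_\nu$ are elementary in these two free products. Hence $G\to G_\nu$ is elementary.
\end{proof}

\section{Construction of the monsters}\label{MonsterSec}

\subsection{The inductive step}

\begin{lemma}\label{Peripheral}
Let $G$ be torsion-free hyperbolic, and let $\mathcal C$ be a finite collection of pairwise non conjugate maximal cyclic subgroups. Let $H\leq G$ be non cyclic and let $s\in G\setminus H$. There are $w\in H$ and a rank two free subgroup $U\leq H$ such that $P=U*\langle sw\rangle$ is a proper free subgroup of rank three, and $\{P\}\cup\mathcal C$ is a malnormal collection of quasiconvex subgroups.
\end{lemma}

\begin{proof}
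By \cite[Theorem C]{Kap}, $H$ contains a free subgroup of rank two which is malnormal and quasiconvex in $G$. This subgroup contains malnormal subgroups of every finite rank. Decompose one of large rank as a free product of factors of rank two. The conjugates of a member of $\mathcal C$ meet at most one factor non trivially. So there are factors $U,V$ such that $\{U,V\}\cup\mathcal C$ is malnormal.

In $G*\langle t\rangle$, consider the quasiconvex subgroups $V*\langle t\rangle$ and $U*\langle st\rangle$. We claim that together with $\mathcal C$ they form a malnormal collection.

Use the Bass--Serre tree in which the edge $g$ joins $gG$ to $gtG$. The orbit of the edge $1$ under the first subgroup is a subtree, and so is the orbit of the edge $s$ under the second. Distinct translates of either subtree have no common edge.

At the vertex $G$, the first subtree has outgoing edges $V$ and incoming edges $Vt^{-1}$. The second has outgoing edges $Us$ and incoming edges $Ut^{-1}$. The three intersections
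\[
(V\cap s^{-1}Us)\setminus\{1\},\qquad(V\cap U)\setminus\{1\},\qquad V\cap s^{-1}U
\]
are empty, the last because $s\notin H$. Hence no translate of one subtree shares two adjacent edges with the other.

An element violating malnormality must therefore be elliptic. It fixes a unique vertex, and malnormality of $\{U,V\}\cup\mathcal C$ in $G$ rules it out. This proves the claim.

By Lemma \ref{Retractions}, there is a retraction $V*\langle t\rangle\to V$, $t\mapsto w$, whose kernel avoids the finite set of Theorem \ref{Dehn}. Fill along this kernel, and along the trivial subgroup in the other members of the collection. The resulting group is $G$. So $\{V,U*\langle sw\rangle\}\cup\mathcal C$ is a malnormal collection of quasiconvex subgroups of $G$.
\end{proof}

\begin{prop}\label{Step}
Let $G$ be non cyclic torsion-free hyperbolic, let $H\leq G$ be non cyclic, and let $s\in G$. Let $\Phi$ be a finite set of formulas with parameters true in $G$, and let $R$ be a finite set of generators of maximal cyclic subgroups.

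Then $G$ has a non cyclic torsion-free hyperbolic quotient in which $\Phi$ holds, each element of $R$ generates a maximal cyclic subgroup, and $s$ lies in the image of $H$. If $s\notin H$, the quotient is proper.
\end{prop}

\begin{proof}
We may assume that $s\notin H$. Apply Lemma \ref{Peripheral}, with $\mathcal C$ a set of representatives for the conjugacy classes of the subgroups $\langle r\rangle$, $r\in R$.

Lemma \ref{Retractions} gives asymptotically elementary retractions $f_n:P\to U$. Fill $G$ along $\ker f_n$, with $n$ large. By Theorem \ref{Dehn}, the quotient is torsion-free hyperbolic, $U$ embeds in it, and the members of $\mathcal C$ remain infinite cyclic and malnormal. By Theorem \ref{Filling}, it satisfies $\Phi$. Finally, $sw$ maps into $U$, so $s$ maps into the image of $H$.
\end{proof}

\subsection{The limit group}

\begin{proof}[Proof of Theorem \ref{Main}]
We build successive quotients $G=G_0\to G_1\to\cdots$. Along the way we keep a growing finite set $\Phi$ of formulas and a growing finite set $R$ of generators of maximal cyclic subgroups. Each quotient is taken using Proposition \ref{Step}, so it preserves both.

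We begin by adding to $\Phi$ the sentence that the group is non abelian. We then perform the following countably many tasks, one at each stage $n$.
\begin{enumerate}
\item[(a)] For a formula $\psi$ and a tuple $\bar g$ in $G$, add to $\Phi$ whichever of $\psi(\bar g)$ and $\neg\psi(\bar g)$ holds in $G_n$. If $\psi(\bar g)$ is $\exists x\,\chi(\bar g,x)$ and is true, also add $\chi(\bar g,h)$ for some witness $h$.
\item[(b)] For a formula $\delta(\bar x,\bar y)$, add to $\Phi$ a sentence, true in $G_n$, which bounds the length of the sequences ordered by $\delta$. Such a sentence exists by Fact \ref{Sela}.
\item[(c)] For $a\in G$ which is non trivial in $G_n$, add to $R$ a generator of its centralizer.
\item[(d)] For $a,b,s\in G$ such that $a$ and $b$ do not commute in $G_n$, pass to a quotient in which $s\in\langle a,b\rangle$.
\end{enumerate}

Let $M$ be the direct limit. By (a), Lemma \ref{Limit} applies. So every formula placed in $\Phi$ holds in $M$. In particular $M$ is non abelian, and by (b) it is stable. It is torsion-free, as a direct limit of torsion-free groups.

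By (d), any two non commuting elements generate $M$. If $a\neq1$ in $M$, then by (c) the same element $r$ generates its centralizer in all $G_n$ for large $n$. So its centralizer in $M$ is $\langle r\rangle$. Hence every proper subgroup of $M$ is cyclic.

A proper non trivial normal subgroup would thus be infinite cyclic, and its centralizer would be a cyclic subgroup of index at most two. This is impossible in a non abelian torsion-free group. So $M$ is simple.

It remains to prove the third assertion. Let $\nu$ be infinite. By Lemma \ref{Limit}, the map $G\to G_\nu$ induces an elementary embedding of $M$. Give ${}^*M$ and $G_\nu$ their trivial normal forms. The bijections between finite symmetric sets of letters which preserve types over $M$ form a back-and-forth family of matchings.

By Propositions \ref{Transfer} and \ref{Tarski}, for every tuple $\bar g$ in $M$,
\begin{align*}
M*\F_\omega\models\psi(\bar g)&\iff G_\nu*F(\X)\models\psi(\bar g)\\
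&\iff G_\nu\models\psi(\bar g)\iff M\models\psi(\bar g).
\end{align*}
So $M$ is elementary in $M*\F_\omega$. By Proposition \ref{Tarski}, the free factor $M*\Z$ is also elementary in $M*\F_\omega$. Therefore $M$ is elementary in $M*\Z$.
\end{proof}

\subsection{Homogeneity}

\begin{proof}[Proof of Proposition \ref{Many}]
Let $G=\langle\bar s\mid\Sigma\rangle$ be an infinite torsion-free hyperbolic group with property (T), for instance a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. Every action of $G$ on a real tree has a fixed point. So, by Paulin's argument \cite{Pau}, there are finitely many conjugacy classes of morphisms $G\to G$. Put into $\Phi$ a sentence bounding the number of solutions of $\Sigma$ up to conjugacy.

The resulting monster $M$ has property (T), as a quotient of $G$. The solutions of $\Sigma$ in $M$ have finitely many types. So some formula $\chi$ isolates the type of $\bar s$.

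Let $\bar u,\bar v$ be tuples with the same type, and write $\bar u=\bar w(\bar s)$. Then $\bar v=\bar w(\bar s')$ for some $\bar s'$ satisfying $\chi$. The tuple $\bar s'$ has the same type as $\bar s$, so it generates a non abelian subgroup, which must be $M$. Thus $\bar s\mapsto\bar s'$ defines an automorphism taking $\bar u$ to $\bar v$, and $M$ is homogeneous. The same argument shows that any Tarski monster elementarily equivalent to $M$ is isomorphic to it.

Finally, between any two tasks, Proposition \ref{Step} applied to a proper non cyclic subgroup gives a proper quotient. Choose $k\neq1$ in its kernel. We may either pass to this quotient, or keep the current group and add $k\neq1$ to $\Phi$. These choices give $2^{\aleph_0}$ distinct kernels $\ker(G\to M)$. Each isomorphism type of $M$ accounts for countably many of them. So we obtain $2^{\aleph_0}$ isomorphism types, and hence $2^{\aleph_0}$ theories.
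\end{proof}

\end{document}
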